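# Microscopic universality implies mesoscopic universality for orthogonal polynomial ensembles

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every orthogonal polynomial ensemble on the real line, the normalized standard deviation of the Stieltjes transform is superharmonic and at most 1. The mesoscopic central limit theorem holds exactly when this function tends to 1. We deduce that local convergence to the sine process, with no rate, implies the mesoscopic CLT. For an arbitrary fixed measure, we prove the CLT on all mesoscopic scales at every Lebesgue point of positive density. For unitary ensembles with a continuous potential, we prove both sine-kernel universality and the CLT on all mesoscopic scales at almost every point where the potential is differentiable and the equilibrium density is positive.

## 1. Introduction

Let $\mu$ be a positive measure on $\mathbb R$ with finite moments and more than $n$ points in its support. The orthogonal polynomial ensemble $\mathrm{OPE}(\mu,n)$ is the random configuration $\lambda_1,\dots,\lambda_n$ with law proportional to
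$$\prod_{i<j}(\lambda_i-\lambda_j)^2\prod_j d\mu(\lambda_j).$$
The orthonormal polynomials of $\mu$ satisfy $xp_j=a_{j+1}p_{j+1}+b_{j+1}p_j+a_jp_{j-1}$. The ensemble is determinantal with kernel $K_n(x,y)=\sum_{j<n}p_j(x)p_j(y)$. Put
$$X(f)=\sum_jf(\lambda_j),\qquad \mathring X(f)=X(f)-\mathbb EX(f),\qquad \mathcal E(f)=\frac1{4\pi^2}\iint\Big|\frac{f(x)-f(y)}{x-y}\Big|^2dx\,dy .$$

**Definition.** A sequence $\mathrm{OPE}(\mu_n,n)$ *satisfies the CLT in the window $(x_n,\varepsilon_n)$* if, for every $s>1/2$ and every real $f\in H^s(\mathbb R)$,
$$\mathring X\Big(f\Big(\frac{\cdot-x_n}{\varepsilon_n}\Big)\Big)\longrightarrow N(0,\mathcal E(f))\tag{1.1}$$
in distribution and with all moments. Throughout, $n$ may be restricted to a subsequence.

### Previous results

*Fixed measures.* Breuer and Duits [BD2] proved (1.1) in the bulk for $f\in C^1_c$ when $a_n$ and $b_n$ converge at rate $O(n^{-\gamma})$, on the scales $n^{-\gamma'}$ with $0<\gamma'<\gamma<1$. This hypothesis is global, and it forces the essential support to be one interval. They asked whether regularity of $\mu$ allows the rate condition to be weakened, and what happens for several intervals. Their method has been extended to sparse perturbations [O], to the circle [BO] and to spectral edges [Li].

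On the microscopic scale, Eichinger, Lukić and Simanek [ELS] showed that universality is a local property. For a determinate measure, the sine kernel appears at every Lebesgue point of positive density. To my knowledge, no mesoscopic counterpart was known.

*Varying weights $e^{-nV}dx$.* Lambert [La] proved (1.1) for real analytic $V$, with any number of cuts. His general criterion requires asymptotics of $K_n$ across the whole mesoscopic window, with a power-saving error. For general $\beta$-ensembles, Bekerman and Lodhia [BL] treated smooth one-cut potentials. Peilen [Pe] reached all mesoscopic scales for $V\in C^3$ and $f\in C_c^{13}$, assuming a sufficiently smooth, noncritical equilibrium measure on finitely many intervals.

Sine-kernel universality is known for analytic $V$ [DKMVZ] and for $V\in C^2$ that is locally $C^3$ [PS]. The most general pointwise result I know is due to Levin and Lubinsky [LL], building on Totik [T]. It assumes that $V'$ and the equilibrium density are continuous, and the density positive, near the point. See the survey [Lu].

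### New results

Write $r_z(x)=1/(z-x)$. For $z$ in the upper half-plane $\mathbb C_+$, define
$$\tau(z)=2\operatorname{Im}z\,\sqrt{\operatorname{Var}X(r_z)},\qquad\text{where }\operatorname{Var}Y=\mathbb E|Y-\mathbb EY|^2 .$$

**Theorem 1 (universal bounds and an exact criterion).**

(a) *For every $\mathrm{OPE}(\mu,n)$, the function $\tau$ is superharmonic on $\mathbb C_+$, and $0<\tau\le1$.*

(b) *For $s>1/2$ we have $\operatorname{Var}X(f)\le C_s\|f\|_{H^s}^2$, with $C_s$ independent of $\mu$ and $n$.*

(c) *For any sequence $\mathrm{OPE}(\mu_n,n)$ and any window $(x_n,\varepsilon_n)$, the following are equivalent:*

1. *the CLT holds in the window;*
2. *(1.1) holds in distribution for all real $f\in C_c^\infty$;*
3. *$\tau_n(x_n+\varepsilon_nz)\to1$ for every $z\in\mathbb C_+$.*

By a *sine process* we mean any dilate of the determinantal process with kernel $\frac{\sin\pi\rho(x-y)}{\pi(x-y)}$, either on $\mathbb R$ with $\rho>0$ or on $\mathbb Z$ with $0<\rho<1$.

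**Theorem 2 (microscopic implies mesoscopic).** *Let $\mathrm{OPE}(\mu_n,n)$ be any sequence, and let $0<\delta_n=o(\varepsilon_n)$. Suppose that for almost every $t\in\mathbb R$ there are points $\xi_n=x_n+\varepsilon_nt+O(\delta_n)$ such that $\{(\lambda_j-\xi_n)/\delta_n\}$ converges in law to a sine process, which may depend on $t$. Then the CLT holds in the window $(x_n,\varepsilon_n)$.*

No rate and no uniformity in $t$ are assumed. The theorem also covers discrete ensembles, such as those of [BKMM], wherever the discrete sine limit holds.

Call $x_0$ a *regular point* of a measure $\mu$ if, for some $w_0\in(0,\infty)$,
$$|\mu-w_0\,dx|\big([x_0-r,x_0+r]\big)=o(r)\qquad(r\to0).$$
These are the Lebesgue points of positive density. Almost every point with respect to the absolutely continuous part of $\mu$ is regular.

**Theorem 3 (fixed measures).** *Let $\mu$ be any measure with finite moments, and let $x_0$ be a regular point of $\mu$. Then $\mathrm{OPE}(\mu,n)$ satisfies the CLT in every window $(x_0,\varepsilon_n)$ with*
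$$\varepsilon_n\to0,\qquad \varepsilon_nK_n(x_0,x_0)\to\infty .$$
*If $\mu$ has compact support, this includes all $\varepsilon_n\to0$ with $n\varepsilon_n\to\infty$.*

By [ELS], the mean spacing at $x_0$ is asymptotic to $1/(w_0K_n(x_0,x_0))$, so Theorem 3 covers every mesoscopic scale. It answers both questions of Breuer and Duits: no rate, no convergence of the recurrence coefficients and no condition on the support are needed.

Next let $V:\mathbb R\to\mathbb R$ be continuous with $V(x)/\log|x|\to\infty$ as $|x|\to\infty$, and let $d\mu_n=e^{-nV}dx$. The equilibrium measure $\sigma$ is the probability measure minimizing $\iint\log\frac1{|x-y|}\,d\sigma\, d\sigma+\int V\,d\sigma$. Let $\rho$ be the density of its absolutely continuous part, and put $\widetilde K_n(x,y)=K_n(x,y)e^{-n(V(x)+V(y))/2}$.

**Theorem 4 (unitary ensembles).** *For Lebesgue-almost every $x_0$ at which $V$ is differentiable and $\rho(x_0)>0$, the following hold.*

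(i) *Locally uniformly in $x,y\in\mathbb R$,*
$$\frac1n\widetilde K_n\Big(x_0+\frac xn,\,x_0+\frac yn\Big)\longrightarrow\frac{\sin\pi\rho(x_0)(x-y)}{\pi(x-y)} .$$

(ii) *The CLT holds in every window $(x_0,\varepsilon_n)$ with $\varepsilon_n\to0$ and $n\varepsilon_n\to\infty$.*

*If $V$ is locally Lipschitz, then $\sigma$ is absolutely continuous, and (i) and (ii) hold at every regular point of $\sigma$, hence $\sigma$-almost everywhere.*

Nothing is assumed about the structure of the support of $\sigma$ or the continuity of $\rho$. Part (i) is also new in this generality.

### Method and credit

The main observation is that $\tau$ is the modulus of a transmission coefficient, and that such functions are superharmonic. Lower bounds on $\tau$ therefore pass from small scales to large ones, and the matching upper bound always holds.

Breuer and Duits [BD2] noticed that $\operatorname{Var}X(r_z)$ is a $2\times2$ determinant of Green's function entries. Lemma 2.1 below is known [BDS, BOS], and we include a short proof. For generalized reflection coefficients see Remling [R]. The use of real transfer matrices as hyperbolic isometries goes back to Breimesser and Pearson [BP]. Sections 5 and 6 use Lubinsky's Paley–Wiener and comparison methods (see [Lu]) and the classical discretization of potentials (see [ST]).

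## 2. Proof of Theorem 1

### 2.1. Exact formulas

Fix $\mu$ and $n$, and write $K=K_n$. Let $\Pi$ be the orthogonal projection in $L^2(\mu)$ onto polynomials of degree less than $n$. For vectors in $\mathbb C^2$ write $[a,b]=a_1b_2-a_2b_1$. Define
$$u(z)=\big(a_np_n(z),\,p_{n-1}(z)\big),\qquad v(w)=\int r_w\,u\,d\mu\quad(w\notin\mathbb R).$$
The Christoffel–Darboux formula is $[u(z),u(x)]=(z-x)K(z,x)$. Since $\int K(z,x)\,d\mu(x)=1$, it gives
$$[u(z),v(w)]=1-(w-z)\,\Pi r_w(z).\tag{2.1}$$
In particular $[u(z),v(z)]=1$. It also gives
$$[u(z),u(\bar z)]=(z-\bar z)K(z,\bar z),\qquad [v(z),v(\bar z)]=-(z-\bar z)\,\|r_z-\Pi r_z\|^2_{L^2(\mu)} .\tag{2.2}$$
For the second identity, insert $x-y=(\bar z-y)-(z-x)+(z-\bar z)$ into $\iint(x-y)K(x,y)r_z(x)r_{\bar z}(y)\,d\mu\, d\mu$.

The norm in (2.2) is nonzero, because the support of $\mu$ has more than $n$ points. Hence
$$\alpha=u_1/u_2,\qquad \beta=v_1/v_2$$
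are holomorphic on $\mathbb C\setminus\mathbb R$, commute with complex conjugation, and satisfy $\operatorname{Im}\alpha>0>\operatorname{Im}\beta$ on $\mathbb C_+$.

Let $\chi(z)=\prod_l(z-\lambda_l)$.

**Lemma 2.1.** *For distinct nonreal $z_1,\dots,z_k,w_1,\dots,w_k$,*
$$\det\big(r_{w_j}(z_i)\big)\;\mathbb E\prod_{i=1}^k\frac{\chi(z_i)}{\chi(w_i)}=\det\big(r_{w_j}(z_i)\,[u(z_i),v(w_j)]\big).$$

*Proof.* The function $r_w-r_w\chi/\chi(w)$ is a polynomial of degree less than $n$. With $0\le b<n$, column operations therefore give
$$\det\begin{pmatrix}p_b(\lambda_l)&r_{w_j}(\lambda_l)\\ p_b(z_i)&r_{w_j}(z_i)\end{pmatrix}=\det\big(p_b(\lambda_l)\big)\,\det\big(r_{w_j}(z_i)\big)\prod_i\frac{\chi(z_i)}{\chi(w_i)} .$$
Multiply by $\det(p_b(\lambda_l))/n!$ and integrate against $\mu^{\otimes n}$. The right side becomes the left side of the lemma. By Andréief's identity, the left side becomes
$$\det\begin{pmatrix}I&\int p_ar_{w_j}\,d\mu\\ p_b(z_i)&r_{w_j}(z_i)\end{pmatrix}=\det\big((r_{w_j}-\Pi r_{w_j})(z_i)\big).$$
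Now apply (2.1). ∎

Let $w_1,\dots,w_k$ be distinct and nonreal, and let each $z_i$ be near $w_i$. Define
$$\Psi=\mathbb E\prod_{i=1}^k\frac{\chi(z_i)/\chi(w_i)}{\mathbb E[\chi(z_i)/\chi(w_i)]}.$$
Since $\chi'(w)/\chi(w)=X(r_w)$,
$$\mathbb E\prod_i\mathring X(r_{w_i})=\partial_{z_1}\cdots\partial_{z_k}\Psi\,\big|_{z=w}.\tag{2.3}$$
We have $[u(z),v(w)]=u_2(z)v_2(w)(\alpha(z)-\beta(w))$, so Lemma 2.1 gives
$$\Psi=\frac{\det\big(c_{ij}\frac{w_i-z_i}{w_j-z_i}\big)}{\det\big(\frac{w_i-z_i}{w_j-z_i}\big)},\qquad c_{ij}=\frac{\alpha(z_i)-\beta(w_j)}{\alpha(z_i)-\beta(w_i)} .\tag{2.4}$$
By Cauchy's determinant formula, the denominator equals
$$\prod_{i<j}(1-e_{ij}),\qquad e_{ij}=\frac{(w_i-z_i)(w_j-z_j)}{(w_j-z_i)(w_i-z_j)} .\tag{2.5}$$

For $k=2$ we get $\Psi=(1-e_{12}c_{12}c_{21})/(1-e_{12})$. Thus (2.3) equals $-(1-c_{12}c_{21})/(w_1-w_2)^2$, evaluated at $z_i=w_i$. Taking $w_2=\bar w_1$ yields
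$$\tau=T(\alpha,\beta),\qquad T(a,b):=\sqrt{1-\Big|\frac{a-\bar b}{a-b}\Big|^2}=\frac{2\sqrt{\operatorname{Im}a\,|\operatorname{Im}b|}}{|a-b|}.\tag{2.6}$$
For $a\in\mathbb C_+$ and $b\in\mathbb C_-$ we have $0<T(a,b)\le1$, with equality exactly when $a=\bar b$. Applying the same element of $\mathrm{PSL}_2(\mathbb R)$ to $a$ and $b$ does not change $T$.

### 2.2. Superharmonicity

**Lemma 2.2.** *If $\alpha:\mathbb C_+\to\mathbb C_+$ and $\beta:\mathbb C_+\to\mathbb C_-$ are any holomorphic functions, then $T(\alpha,\beta)$ is an infimum of positive harmonic functions.*

*Proof.* Consider the holomorphic symmetric matrix
$$M=\frac1{\beta-\alpha}\begin{pmatrix}\alpha\beta&\frac{\alpha+\beta}2\\ \frac{\alpha+\beta}2&1\end{pmatrix}.$$
With $\mathbf a=(\alpha,1)^{\mathsf T}$ and $\mathbf b=(\beta,1)^{\mathsf T}$, an entrywise computation gives
$$\operatorname{Im}M=\frac{\operatorname{Im}\alpha\;\mathbf b\mathbf b^*+|\operatorname{Im}\beta|\;\mathbf a\mathbf a^*}{|\alpha-\beta|^2}.$$
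So $\operatorname{Im}M$ is positive definite, with determinant $\operatorname{Im}\alpha\,|\operatorname{Im}\beta|/|\alpha-\beta|^2$. By the arithmetic–geometric mean inequality,
$$T(\alpha,\beta)=2\sqrt{\det\operatorname{Im}M}=\min_A\operatorname{tr}(A\operatorname{Im}M),$$
where $A$ runs over real positive definite matrices of determinant 1. Each function $\operatorname{tr}(A\operatorname{Im}M)$ is positive and harmonic. ∎

Together with (2.6), this proves Theorem 1(a).

Let $d\omega_z(x)=\operatorname{Im}z\,dx/(\pi|x-z|^2)$, and let $d(z,z')$ be the distance in the metric $|dz|/\operatorname{Im}z$. The function $t=T(\alpha,\beta)$ inherits two inequalities from positive harmonic functions:
$$t(z)\ge\int t(x+ih)\,d\omega_{z-ih}(x)\qquad(0<h<\operatorname{Im}z),\tag{2.7}$$
$$t(z)\ge e^{-d(z,z')}\,t(z').\tag{2.8}$$

**Lemma 2.3.** *Let $(\alpha_n,\beta_n)$ be pairs as in Lemma 2.2, with $T(\alpha_n,\beta_n)\to1$ pointwise on $\mathbb C_+$. Then there are increasing real affine maps $A_n$ such that $A_n\alpha_n\to i$ and $A_n\beta_n\to-i$ locally uniformly on $\mathbb C_+$.*

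*Proof.* Choose $A_n$ with $A_n\alpha_n(i)=i$. Then $A_n\beta_n(i)\to-i$. By Montel's theorem, every subsequence has a further subsequence converging to a pair $(\alpha,\beta)$ of the same kind. This pair has $T\equiv1$, so $\alpha=\bar\beta$. Hence $\alpha$ is both holomorphic and antiholomorphic, and $\alpha\equiv i$. ∎

### 2.3. Proof of (b)

We may assume $1/2<s<1$. Put $d\nu=\frac12(x-y)^2K(x,y)^2\,d\mu(x)\,d\mu(y)$. The standard variance formula is
$$\operatorname{Var}X(f)=\iint\Big|\frac{f(x)-f(y)}{x-y}\Big|^2d\nu .\tag{2.9}$$
Thus $\tau\le1$ says that
$$\iint\frac{d\nu}{|x-z|^2|y-z|^2}\le\frac1{4(\operatorname{Im}z)^2}.\tag{2.10}$$
For an interval $I$, take $z$ at height $|I|/2$ above its midpoint. This gives $\nu(I\times I)\le|I|^2/4$.

Let $h=2^{-k}$ with $k\ge0$. The region $h/2<|x-y|\le h$ is covered by the squares $I\times I$ with $I=[jh,(j+2)h]$, $j\in\mathbb Z$. By the fractional Morrey inequality, its contribution to (2.9) is at most
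$$4\sum_I(\operatorname{osc}_If)^2\le Ch^{2s-1}\sum_I\iint_{I\times I}\frac{|f(x)-f(y)|^2}{|x-y|^{1+2s}}\,dx\,dy\le C'h^{2s-1}\|f\|_{H^s}^2 .$$
This is summable in $k$.

If $x\in[j,j+1]$ and $|x-y|>1$, then $|x-y|^{-2}\le12\,|x-z|^{-2}|y-z|^{-2}$ for $z=j+i$. By (2.10) and symmetry, the region $|x-y|>1$ contributes at most $12\sum_j\sup_{[j,j+1]}|f|^2\le C\|f\|_{H^s}^2$. ∎

An affine image of an OPE is again an OPE. So (b) holds, with the same right side, for every translate and dilate of $f$.

### 2.4. Proof of (c)

After an affine change of variables we may take $x_n=0$ and $\varepsilon_n=1$. We use the following bound [BD1, Lemma 2.2]. There is a universal constant $A$ such that, for bounded real $f$,
$$\big|\log\mathbb Ee^{t\mathring X(f)}\big|\le A\,t^2\operatorname{Var}X(f)\qquad\text{for }|t|\le1/(3\|f\|_\infty).$$
Combined with (b), it shows that for $f\in H^s$, convergence in distribution implies convergence of all moments.

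Clearly 1 implies 2. If 2 holds, then $\operatorname{Var}X(f)\to\mathcal E(f)$ for real $f\in C_c^\infty$. By (b) and density, this extends to the real and imaginary parts of $r_z$. Since $\mathcal E(r_z)=(2\operatorname{Im}z)^{-2}$, we obtain 3.

Assume 3. The numbers $c_{ij}$ do not change when the same real affine map is applied to $\alpha$ and $\beta$. By Lemma 2.3, $c_{ij}\to1$ if $w_i,w_j$ lie in the same half-plane, and $c_{ij}\to0$ otherwise. The numerator in (2.4) therefore tends to a product of two Cauchy determinants. By (2.5),
$$\Psi\longrightarrow\prod{}'\,(1-e_{ij})^{-1}$$
locally uniformly, where the product is over pairs $i<j$ with $w_i,w_j$ in opposite half-planes.

Put $h_i=z_i-w_i$. Then $e_{ij}=h_ih_j\big(-(w_i-w_j)^{-2}+O(|h_i|+|h_j|)\big)$. Extracting the coefficient of $h_1\cdots h_k$ and using (2.3), we obtain
$$\mathbb E\prod_{i=1}^k\mathring X(r_{w_i})\longrightarrow\sum_{\text{pairings}}\ \prod_{\{i,j\}}\Gamma(w_i,w_j).\tag{2.11}$$
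Here $\Gamma(w,w')=-(w-w')^{-2}$ for points in opposite half-planes, and $\Gamma(w,w')=0$ otherwise.

The convergence in (2.11) is locally uniform where the $w_i$ are distinct, and both sides are holomorphic on $(\mathbb C\setminus\mathbb R)^k$. Cauchy's formula on a product of small disjoint circles extends it to coinciding points.

The difference quotient of $r_w$ is $r_w(x)r_w(y)$, and residues give $\frac1{4\pi^2}\big(\int r_wr_{w'}\,dx\big)^2=\Gamma(w,w')$. So (2.11) is Wick's formula for the quadratic form $\mathcal E$. This proves (1.1) for real $f$ in the span of the $r_w$.

That span is closed under conjugation and dense in $H^s$. Indeed, if an element of $H^{-s}$ annihilates every $r_w$, then its Fourier transform has vanishing Laplace transform on each half-line, so it is zero. By (b) and $\mathcal E(f)\le C\|f\|_{H^s}^2$, (1.1) extends to all real $f\in H^s$. ∎

## 3. Proof of Theorem 2

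Rescale so that $x_n=0$ and $\varepsilon_n=1$. Then $\delta_n\to0$. Fix $t$ as in the hypothesis, and let $\Xi$ be the limiting sine process.

For complex $g\in C_c^\infty$,
$$\operatorname{Var}\Xi\big(g(\cdot/L)\big)\to\mathcal E(g)\qquad(L\to\infty).\tag{3.1}$$
To see this, let $D(x,y)=|g(x)-g(y)|^2/(x-y)^2$. This function is continuous and is $O\big((1+x^2)^{-1}(1+y^2)^{-1}\big)$. A dilation of $\Xi$ only changes $L$. For the process on $\mathbb R$, the variance is
$$\frac1{2\pi^2}\iint D(x,y)\sin^2\big(\pi\rho L(x-y)\big)\,dx\,dy .$$
For the process on $\mathbb Z$, it is the corresponding Riemann sum of mesh $1/L$. In both cases the rapidly oscillating factor averages to $1/2$, which gives (3.1).

Given $\eta>0$, choose $g\in C_c^\infty$ with $\|g-r_i\|_{H^1}<\eta$. The number $\tau_n(\xi+iy)$ is twice the standard deviation of $X\big(r_i((\cdot-\xi)/y)\big)$. Variance is lower semicontinuous under convergence in law, so Theorem 1(b) gives
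$$\liminf_n\tau_n(\xi_n+iL\delta_n)\ge2\sqrt{\operatorname{Var}\Xi(g(\cdot/L))}-C\eta .$$
The hyperbolic distance from $\xi_n+iL\delta_n$ to $t+iL\delta_n$ is $O(1/L)$, uniformly in $n$. Use (2.8), (3.1) and $\mathcal E(r_i)=1/4$, and let $\eta\to0$. We obtain
$$\lim_{L\to\infty}\liminf_n\tau_n(t+iL\delta_n)=1\qquad\text{for almost every }t.$$

By (2.7) and Fatou's lemma, for all $z\in\mathbb C_+$ and $L>0$,
$$\liminf_n\tau_n(z)\ge\int\liminf_n\tau_n(t+iL\delta_n)\,d\omega_z(t).$$
The right side tends to 1 as $L\to\infty$. Since $\tau_n\le1$, we get $\tau_n(z)\to1$, and Theorem 1(c) applies. ∎

## 4. Proof of Theorem 3

We first replace the boundary condition at the start of the recurrence by one matched to $\mu$ near $x_0$. We then show that the replacement has no effect on mesoscopic scales.

**Step 1: a bound independent of $n$.** Let
$$m(z)=\int r_z\,d\mu,\qquad q_j(z)=\int\frac{p_j(z)-p_j(x)}{z-x}\,d\mu(x).$$
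For $\zeta\in\mathbb C$ put $y_j=\zeta p_j(z)-q_j(z)$. Since $\int r_zp_j\,d\mu=m(z)p_j(z)-q_j(z)$,
$$v^\zeta:=(a_ny_n,\,y_{n-1})=v(z)+(\zeta-m(z))\,u(z).\tag{4.1}$$
The $y_j$ satisfy the three-term recurrence for $j\ge1$, and $a_1y_1/y_0=z-b_1-\mu(\mathbb R)/\zeta$. Setting $a_0^2=\mu(\mathbb R)$, we get
$$\Phi_z(\zeta):=v_1^\zeta/v_2^\zeta=\phi_n\circ\dots\circ\phi_1(\zeta),\qquad\phi_j(t)=z-b_j-a_{j-1}^2/t .$$
Thus $\Phi_z$ maps $\mathbb C_+$ into itself when $\operatorname{Im}z\ge0$, and $\Phi_x\in\mathrm{PSL}_2(\mathbb R)$ for real $x$. Also $\beta(z)=\Phi_z(m(z))$.

For $\zeta\in\mathbb C_+$ put $\tilde\alpha(z)=\Phi_z(\zeta)$. At any $x$ where $m(x+i0)$ exists and is nonreal, invariance of $T$ gives
$$T(\tilde\alpha,\beta)(x+ih)\to T\big(\zeta,m(x+i0)\big)\qquad(h\downarrow0).$$
At almost every other $x$, the value $m(x+i0)$ is real and $T(\zeta,m(x+i0))=0$. By (2.7) and Fatou's lemma,
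$$T(\tilde\alpha,\beta)(z)\ge\int T\big(\zeta,m(x+i0)\big)\,d\omega_z(x).\tag{4.2}$$

**Step 2: the choice of $\zeta$.** Let $z_n=x_0+i\varepsilon_n$ and $\zeta_n=\overline{m(z_n)}$. Write $\mu-w_0\,dx=\kappa_+-\kappa_-$ for the Jordan decomposition. Let $F_\pm$ be the holomorphic function on $\mathbb C_+$ that is real at $z_n$ and whose real part is the Poisson integral of $\kappa_\pm$.

Since $x_0$ is regular, $F_\pm(z_n)\to0$. In particular $\operatorname{Im}\zeta_n\to\pi w_0$. The function $m+i\pi(F_+-F_-)$ has constant imaginary part, so it is constant.

Following Kolmogorov, note that $|F_\pm|^{1/2}\le\sqrt2\operatorname{Re}F_\pm^{1/2}$, and that the right side is a nonnegative harmonic function. Hence $\int|F_\pm(x+i0)|^{1/2}\,d\omega_{z_n}\le\sqrt{2F_\pm(z_n)}$. It follows that
$$\int|m(x+i0)-m(z_n)|^{1/2}\,d\omega_{z_n}(x)\to0 .$$
Consequently $\int\big(1-T(\zeta_n,m(x+i0))\big)\,d\omega_{z_n}\to0$.

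For fixed $\xi\in\mathbb C_+$ we have $\omega_{x_0+\varepsilon_n\xi}\le C_\xi\,\omega_{z_n}$. So (4.2), with $\zeta=\zeta_n$, gives $T(\tilde\alpha_n,\beta_n)(x_0+\varepsilon_n\xi)\to1$. By Lemma 2.3 there are increasing real affine maps $A_n$ with
$$A_n\tilde\alpha_n(x_0+\varepsilon_n\xi)\to i,\qquad A_n\beta_n(x_0+\varepsilon_n\xi)\to-i .\tag{4.3}$$

**Step 3: returning to $\alpha$.** We have $|[v^\zeta,u]|=1$ and $|[v,\bar u]|=|\beta-\bar\alpha|/|\beta-\alpha|\le1$. Also $|\zeta-m(z)|\ge\operatorname{Im}\zeta$. By (4.1) and (2.2),
$$\Big|\frac{\tilde\alpha-\alpha}{\tilde\alpha-\bar\alpha}\Big|=\frac1{|[v^\zeta,\bar u]|}\le\frac1{2\operatorname{Im}\zeta\,\operatorname{Im}z\,K_n(z,\bar z)-1},$$
provided the last denominator is positive.

The zeros of each $p_j$ are real, so $K_n(z,\bar z)\ge K_n(x_0,x_0)$ when $\operatorname{Re}z=x_0$. The bound therefore tends to 0 at $z=x_0+i\varepsilon_ny$, for each $y>0$. Its left side is unchanged by $A_n$.

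By (4.3), $A_n\alpha_n(x_0+\varepsilon_n\xi)\to i$ on the positive imaginary axis. Montel's theorem and the identity theorem extend this to all $\xi\in\mathbb C_+$. Hence $\tau_n(x_0+\varepsilon_n\xi)\to T(i,-i)=1$, and Theorem 1(c) gives the CLT.

**Step 4: compact support.** Suppose $\operatorname{supp}\mu\subset[x_0-R,x_0+R]$. Let $k\in\{n-1,n\}$ be odd, and put $t=(x-x_0)/R$. Then $p(x)=\sin(k\arcsin t)/(kt)$ is a polynomial of degree less than $n$. It satisfies $p(x_0)=1$, and $|p|\le\min(1,1/(k|t|))$ on the support. Since $\mu([x_0-r,x_0+r])\le Cr$ for all $r>0$, we get $\int p^2\,d\mu\le C'/n$. Therefore $K_n(x_0,x_0)\ge n/C'$. ∎

## 5. Lipschitz potentials

We use the following standard facts [ST, Chapter I]. For continuous $V$ with the stated growth, $\sigma$ has compact support $\Sigma$. For a suitable constant $c_V$, the function
$$G(z)=G_V(z)=\int\log|z-t|\,d\sigma(t)+c_V$$
is continuous on $\mathbb C$ and satisfies $2G\le V$ on $\mathbb R$, with equality on $\Sigma$.

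We also use two facts about a holomorphic function $h$ on $\mathbb C_+$ with $|\operatorname{Re}h|\le\Lambda$. The Schwarz–Pick lemma gives
$$|h(z)-h(i)|\le C\Lambda\,d(z,i)\le C\Lambda\log\frac{1+|z|^2}{\operatorname{Im}z}.\tag{5.1}$$
When transplanted to the disc, $h$ belongs to the Hardy space $H^2$. So it is the Poisson integral of its boundary values, and by Parseval's identity
$$\int|h(x+i0)-h(i)|^2\,d\omega_i(x)\le2\Lambda^2 .\tag{5.2}$$

**Proposition 5.1.** *Suppose $V$ is Lipschitz on an open interval containing $\Sigma$. Then $\sigma$ is absolutely continuous. If $\xi_n\in\mathbb R$ and the measures $\sigma_n=n\,\sigma(\xi_n+\cdot/n)$ converge vaguely to $\rho_0\,dx$ with $\rho_0>0$, then locally uniformly*
$$\frac1n\widetilde K_n\Big(\xi_n+\frac xn,\,\xi_n+\frac yn\Big)\longrightarrow\frac{\sin\pi\rho_0(x-y)}{\pi(x-y)} .$$

*Proof.* Since the limit is specified, we may pass to subsequences freely.

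**Step 1: the rescaled potential.** Let $\Lambda$ be a Lipschitz constant of $V/2$ on the given interval. For small real $h$, the function $G(z+h)-G(z)$ is subharmonic off $\Sigma$, vanishes at infinity, and is at most $\Lambda|h|$ on $\Sigma$. It is therefore at most $\Lambda|h|$ everywhere. So $G$ is $\Lambda$-Lipschitz on every horizontal line.

It follows that $g(z)=\int r_z\,d\sigma=\partial_xG-i\partial_yG$ satisfies $|\operatorname{Re}g|\le\Lambda$ on $\mathbb C_+$. Hence $g$ is the Poisson integral of its boundary values, and $\sigma$ is absolutely continuous with density $-\operatorname{Im}g(x+i0)/\pi$.

Put
$$g_n(z)=g\Big(\xi_n+\frac zn\Big),\qquad G_n(z)=nG\Big(\xi_n+\frac zn\Big)-nG(\xi_n),\qquad W_n(x)=\frac n2V\Big(\xi_n+\frac xn\Big)-nG(\xi_n).$$
By (5.2), $|\pi\sigma_n([-1,1])+2\operatorname{Im}g_n(i)|\le C$, so $g_n(i)$ is bounded. Then (5.1) gives
$$|\nabla G_n(z)|\le C\big(\log(2+|z|)+\big|\log|\operatorname{Im}z|\big|\big).$$
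Integrate this vertically and use the horizontal Lipschitz bound. We find that the $G_n$ are locally equicontinuous, and that
$$|G_n(z')-G_n(z)|\le C_0\log(2+|z|)\qquad\text{for }|z'-z|\le1.\tag{5.3}$$

Since $\Delta G_n=2\pi\sigma_n$, any limit of $G_n$ equals $\pi\rho_0|\operatorname{Im}z|$ plus an entire harmonic function. That function is even in $\operatorname{Im}z$, vanishes at 0, and has bounded $x$-derivative. By Liouville's theorem we may assume that
$$G_n(x+iy)\to\pi\rho_0|y|+cx$$
locally uniformly, for some real $c$.

Let $\Sigma_n=\operatorname{supp}\sigma_n$. We have $W_n\ge G_n$ on $\mathbb R$. Within any fixed distance of $\Sigma_n$, for large $n$, we also have $W_n-G_n\le2\Lambda\operatorname{dist}(\cdot,\Sigma_n)$. Since $\rho_0>0$, this distance tends to 0 locally uniformly. So $W_n(x)\to cx$ locally uniformly.

Write $\|P\|_n^2=\int|P|^2e^{-2W_n}dx$. Let $\mathrm{PW}$ be the Paley–Wiener space of entire functions of exponential type at most $\pi\rho_0$ that are square integrable on $\mathbb R$.

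**Step 2: limits of polynomials lie in $\mathrm{PW}$.** Fix an integer $k\ge C_0/2$. We claim that, for large $n$ and every polynomial $P$ of degree less than $n$,
$$|P(z)|\le C\,(2+|z|)^k\,e^{G_n(z)}\,\|P\|_n\qquad(z\in\mathbb C).\tag{5.4}$$

Let $\psi(z)=\frac12\int_{-1}^1\log|z-t|\,dt$, so that $e^{\psi(z)}\asymp2+|z|$. The continuous function $|P|e^{-G_n-k\psi}$ vanishes at infinity, and its logarithm is subharmonic off $\Sigma_n\cup[-1,1]$. It therefore attains its maximum $M$ at a point $x_1$ of that set.

By (5.3), $|P(z)|\le C(2+|x_1|)^{C_0}|P(x_1)|$ for $|z-x_1|\le1$. By Cauchy's estimate, $|P|\ge|P(x_1)|/2$ on an interval about $x_1$ of length $c_1(2+|x_1|)^{-C_0}$. This interval lies within distance 3 of $\Sigma_n$, so $W_n\le G_n(x_1)+C$ on it. Therefore
$$\|P\|_n^2\ge c_2\,(2+|x_1|)^{-C_0}\,|P(x_1)|^2e^{-2G_n(x_1)}\ge c_3M^2 .$$
This proves (5.4).

Now suppose $\deg P_n<n$ and $\|P_n\|_n$ is bounded. By (5.4), a subsequence of $e^{-cz}P_n(z)$ converges locally uniformly to an entire function $F$ of exponential type at most $\pi\rho_0$. Along that subsequence $P_ne^{-W_n}\to F$ weakly in $L^2(\mathbb R)$. Thus $F\in\mathrm{PW}$.

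**Step 3: a complete system of strong limits.** Choose $t_1<\dots<t_n$ with $\sigma_n((-\infty,t_j])=j-\frac12$. The function
$$s(t)=\#\{j:t_j\le t\}-\sigma_n((-\infty,t])$$
has compact support, and $|s|\le1/2$. Let $Q_n$ be the positive multiple of $\prod_j(z-t_j)$ with $|Q_n(i)|=e^{G_n(i)}$.

Integration by parts shows that, up to an additive constant, $\log|Q_n|-G_n$ is the real part of $\int s(t)r_z(t)\,dt$. The imaginary part of this integral is bounded by $\pi/2$. By (5.1), for some integer $\ell\ge1$ independent of $n$,
$$|Q_n(z)|\le C(2+|z|)^\ell e^{G_n(z)}\tag{5.5}$$
when $|\operatorname{Im}z|\ge1$. Since $|Q_n(x+iy)|$ increases with $|y|$, (5.3) extends this bound to all $z$ after enlarging $\ell$.

Along a subsequence, $e^{-cz}Q_n$ converges to a real entire function $Q$ of exponential type, with $Q(i)\ne0$. Along a further subsequence, the zeros $t_j$ converge to a lattice $\theta_j=\theta+j/\rho_0$, $j\in\mathbb Z$, with one zero for each lattice point. By the theorems of Hurwitz and Hadamard,
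$$Q(z)=Ae^{bz}\sin\pi\rho_0(z-\theta),$$
with $A\ne0$ and $b$ real. By (5.5), $Q$ is polynomially bounded on $\mathbb R$, so $b=0$.

Fix $j\in\mathbb Z$. Divide $Q_n$ by the $\ell+1$ linear factors whose zeros tend to $\theta_j,\dots,\theta_{j+\ell}$, and call the quotient $P_{n,j}$. Its degree is less than $n$. By (5.5) and local convergence, $|P_{n,j}|e^{-W_n}\le C_j/(1+|x|)$ on $\mathbb R$. Hence
$$P_{n,j}\,e^{-W_n}\longrightarrow F_j:=\frac{Q(x)}{(x-\theta_j)\cdots(x-\theta_{j+\ell})}\qquad\text{pointwise and in }L^2(\mathbb R).\tag{5.6}$$

The functions $E_j=Q(x)/(x-\theta_j)$ form an orthogonal basis of $\mathrm{PW}$, and they have equal norms. By partial fractions, $F_j$ is a nonzero multiple of the $\ell$-th difference of the sequence $(E_j)$. If $F\in\mathrm{PW}$ is orthogonal to all $F_j$, then $\langle F,E_j\rangle$ is a polynomial in $j$. It is also square summable, so $F=0$. Thus the $F_j$ are complete in $\mathrm{PW}$.

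**Step 4: the kernel.** Let $\mathsf k_n$ be the Christoffel–Darboux kernel of order $n$ for $e^{-2W_n}dx$. The quantity in the proposition equals $\mathsf k_n(x,y)e^{-W_n(x)-W_n(y)}$. By (5.4), a subsequence of $e^{-c(z+w)}\mathsf k_n(z,w)$ converges locally uniformly on $\mathbb C^2$ to some $\mathsf k(z,w)$.

For real $y$, the squared norms $\|\mathsf k_n(\cdot,y)\|_n^2=\mathsf k_n(y,y)$ are bounded. By Step 2, $\mathsf k_n(\cdot,y)e^{-W_n-W_n(y)}$ converges weakly in $L^2$ to $\mathsf k(\cdot,y)\in\mathrm{PW}$. Pair this with (5.6) and use the reproducing property of $\mathsf k_n$. We get
$$\int F_j(x)\,\mathsf k(x,y)\,dx=F_j(y)\qquad\text{for all }j .$$
By completeness, $\mathsf k$ is the reproducing kernel of $\mathrm{PW}$, which is the sine kernel. ∎

**Proof of Theorem 4 for locally Lipschitz $V$.** Let $x_0$ be a regular point of $\sigma$. Part (i) is Proposition 5.1 with $\xi_n=x_0$.

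For (ii), regularity of $x_0$ and $n\varepsilon_n\to\infty$ give, for every $R$,
$$\int_{-R}^R\int_{-R}^R\big|\rho(x_0+\varepsilon_nt+x/n)-\rho(x_0)\big|\,dx\,dt\to0 .$$
So every subsequence has a further subsequence along which Proposition 5.1 applies to $\xi_n=x_0+\varepsilon_nt$ for almost every $t$. Locally uniform convergence of the kernels implies convergence in law of the point processes. Theorem 2, with $\delta_n=1/n$, gives (ii). ∎

## 6. Continuous potentials

We squeeze $V$ between Lipschitz potentials. The maximum principle on the complement of the support of the equilibrium measure of $V_2$ shows that
$$V_1\le V_2+2\eta\quad\Longrightarrow\quad G_{V_1}\le G_{V_2}+\eta .\tag{6.1}$$

We also need the standard comparison principle. Let $U_1,U_2$ be continuous subharmonic functions on $\mathbb C$, both equal to $M\log|z|+O(1)$ at infinity, with Riesz measures $\nu_1,\nu_2$. Then
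$$\nu_1(U_1>U_2)\le\nu_2(U_1>U_2).\tag{6.2}$$
Indeed, the Riesz measure of $\max(U_1,U_2+\epsilon)$ also has mass $M$. Hence $\nu_1(U_1>U_2+\epsilon)+\nu_2(U_1<U_2+\epsilon)\le M=\nu_2(\mathbb C)$. Letting $\epsilon\downarrow0$ gives (6.2).

**Step 1: Lipschitz envelopes.** Choose a compact interval $I$ outside which $V-2G\ge1$. Let $\vartheta:\mathbb R\to[0,1]$ be continuous, equal to 1 near $I$, and supported in a compact interval $I'$. For integers $N$ define
$$V_N^+(x)=(1-\vartheta(x))V(x)+\vartheta(x)\max_{t\in I'}\big(V(t)-N|x-t|\big),$$
$$V_N^-(x)=(1-\vartheta(x))V(x)+\vartheta(x)\min_{t\in I'}\big(V(t)+N|x-t|\big).$$
These functions are Lipschitz near $I$, and $V_N^+\downarrow V$ and $V_N^-\uparrow V$ uniformly. By (6.1), the corresponding functions satisfy $G_N^+\downarrow G$ and $G_N^-\uparrow G$ uniformly.

On the support of the equilibrium measure of $V_N^\pm$ we have $V-2G\le2\|V-V_N^\pm\|_\infty$. So for large $N$ this support lies in $I$, and Proposition 5.1 applies to $V_N^\pm$. Let $\rho_N^\pm$ be the equilibrium densities.

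The compact sets $B_N=\{x\in\Sigma:V_N^+(x)=V_N^-(x)\}$ increase with $N$. Their union contains every point of $\Sigma$ at which $V$ is differentiable. On $B_N$ we have $G_N^+=G$, because $2G\le2G_N^+\le V_N^+=2G$ there.

**Step 2: contact from below.** Fix a nonempty $B=B_{N_1}$. We claim that for $\sigma$-almost every $x\in B$ we have $G_N^-(x)=G(x)$ for all large $N$.

For $0<\eta<1$ let $\varphi=\min(N_1\operatorname{dist}(\cdot,B),\eta)$ and $\widehat G=G_{V-2\varphi}$. For $N\ge N_1$,
$$V-V_N^-\le V_{N_1}^+-V_{N_1}^-\le2N_1\operatorname{dist}(\cdot,B).$$
Hence, for large $N$, we have $V-2\varphi\le V_N^-$ and $\widehat G\le G_N^-\le G$. It suffices to show that $\sigma(\{x\in B:\widehat G(x)<G(x)\})\to0$ as $\eta\to0$.

Write $\mathcal L\kappa(z)=\int\log|z-t|\,\kappa(t)\,dt$. The function $\varphi-\eta$ is Lipschitz and supported in a fixed compact interval. So $\varphi-\eta=\mathcal L\kappa$ on $\mathbb R$, where $\kappa=-\pi^{-1}(-d^2/dx^2)^{1/2}(\varphi-\eta)$ is a constant multiple of the Hilbert transform of $\varphi'$.

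We have $\int\kappa=0$, and $|\kappa(t)|\le C\eta/t^2$ outside a fixed interval. Moreover,
$$\pi^2\|\kappa\|_2^2=\|\varphi'\|_2^2\le N_1^2\,\big|\{0<\operatorname{dist}(\cdot,B)<\eta/N_1\}\big|\to0\qquad(\eta\to0).$$
Thus $\|\kappa\|_1\to0$.

Let $\kappa_\pm$ be the positive and negative parts of $\kappa$. Apply (6.2) to
$$U_1=G+\mathcal L\kappa_-,\qquad U_2=\widehat G+\eta+\mathcal L\kappa_+ .$$
On $\mathbb R$ we have $U_1-U_2=G-\widehat G-\varphi$. This is nonpositive on the support of the equilibrium measure of $V-2\varphi$, because $\widehat G+\varphi=V/2$ there. Hence $\sigma(U_1>U_2)\le\|\kappa\|_1$. Since $\varphi=0$ on $B$, the claim follows.

**Step 3: the densities converge.** A $\sigma$-null set meets $\{\rho>0\}$ in a Lebesgue-null set. So almost every $x_0$ at which $V$ is differentiable and $\rho(x_0)>0$ has the following properties, for all large $N$:

- $x_0\in B_N$ and $G_N^-(x_0)=G(x_0)=G_N^+(x_0)$;
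- $x_0$ is a Lebesgue point of $\sigma$ and of $\rho_N^\pm$;
- $V_N^\pm$ are differentiable at $x_0$.

Fix such a point. Since $\partial_yG$ is $\pi$ times the Poisson integral of $\sigma$,
$$\pi\rho(x_0)=\lim_{y\downarrow0}\frac{G(x_0+iy)-G(x_0)}y ,$$
and the same holds for $\rho_N^\pm$ and $G_N^\pm$. Hence $\rho_N^-(x_0)\le\rho(x_0)\le\rho_N^+(x_0)$.

The function $G_N^+-G_N^-$ is nonnegative, bounded, continuous and harmonic on $\mathbb C_+$, and it vanishes at $x_0$. Its Poisson representation and monotone convergence give
$$\rho_N^+(x_0)-\rho_N^-(x_0)=\frac1{\pi^2}\int\frac{G_N^+(t)-G_N^-(t)}{(t-x_0)^2}\,dt .$$
The left side is finite, and the integrand decreases to 0 as $N\to\infty$. Therefore $\rho_N^\pm(x_0)\to\rho(x_0)$. In particular $\rho_N^-(x_0)>0$ for large $N$.

**Step 4: proof of (i).** Fix a large $N$, and let $K_n^\pm$ be the Christoffel–Darboux kernels of $e^{-nV_N^\pm}dx$. The three weights are ordered, so their Gram matrices are ordered. Hence $K_n^+-K_n$ and $K_n-K_n^-$ are positive semidefinite kernels, and
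$$|(K_n^+-K_n)(a,b)|^2\le(K_n^+-K_n^-)(a,a)\;(K_n^+-K_n^-)(b,b).\tag{6.3}$$

The nonnegative function $V_N^+-V_N^-$ vanishes at $x_0$ and is differentiable there, so it is $o(|x-x_0|)$. The ratios of the three weights at $x_0+x/n$ therefore tend to 1, locally uniformly in $x$.

Apply Proposition 5.1 to $V_N^\pm$ and use (6.3). For every $R$,
$$\limsup_n\sup_{|x|,|y|\le R}\Big|\frac1n\widetilde K_n\Big(x_0+\frac xn,x_0+\frac yn\Big)-\frac{\sin\pi\rho_N^+(x_0)(x-y)}{\pi(x-y)}\Big|\le\rho_N^+(x_0)-\rho_N^-(x_0).$$
Letting $N\to\infty$ proves (i).

**Step 5: proof of (ii).** By the theorems of Egorov and Lusin, the set of points just considered is, up to a null set, a countable union of compact sets $F$ on which $\rho$ is continuous and (i) holds uniformly in $x_0$.

Almost every point of $F$ is a density point of $F$. Let $x_0\in F$ be one, and let $\varepsilon_n\to0$ with $n\varepsilon_n\to\infty$. Then $\mathbf 1_F(x_0+\varepsilon_nt)\to1$ in $L^1_{\mathrm{loc}}(dt)$.

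So every subsequence has a further subsequence along which, for almost every $t$, the point $\xi_n=x_0+\varepsilon_nt$ eventually lies in $F$. The kernels rescaled at $\xi_n$ then converge to the sine kernel of density $\rho(x_0)$. Theorem 2, with $\delta_n=1/n$, gives (ii). This completes the proof of Theorem 4. ∎

## 7. Sharpness and scope

**The sine kernel at the centre alone is not enough.** Let $n_k=4^k$ for $k\ge1$. Let $\mu$ be the probability measure with $b_j=0$ and $a_j=1$, except that $a_{n_k}=a_{n_k+1}=n_k^{-1/4}$.

The recurrence at 0 shows that $\mathbf y_j=(p_j(0),q_j(0))^{\mathsf T}$ equals $(\cos\frac{\pi j}2,\sin\frac{\pi j}2)^{\mathsf T}$, except at $j=n_k$, where it is multiplied by $n_k^{1/4}$. Hence $\frac1n\sum_{j<n}\mathbf y_j\mathbf y_j^{\mathsf T}\to\frac12I$. By [ELS, §1], this limit implies that $\int d\mu(x)/(x-z)$ tends to $i$ as $z\to0$ vertically, and hence nontangentially. By the same paper, the rescaled kernels at 0 then converge to the sine kernel, at a scale of order $1/n$.

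On the other hand, $\nu(\mathbb R^2)=a_n^2$, so (2.9) gives
$$\operatorname{Var}X\big(f(n^\gamma\,\cdot)\big)\le a_n^2\,n^{2\gamma}\|f'\|_\infty^2 .$$
For $0<\gamma<1/4$ this tends to 0 along $n_k$, and the CLT fails. Thus Theorem 2 needs sine limits at more than the centre of the window. Likewise, the regular point in Theorem 3 cannot be replaced by the nontangential-limit condition of [ELS].

**Theorem 2 fails for general determinantal processes.** Delete each GUE eigenvalue independently with probability $n^{-1/4}$. The result is determinantal and still has sine limits throughout the bulk. At scale $n^{-1/2}$, however, the deletions alone contribute a variance of order $n^{1/4}$.

**Theorem 1(b) fails at $s=1/2$.** Take $n=1$ and $\mu=\delta_a+\delta_b$. The variance is $|f(a)-f(b)|^2/4$, which is not controlled by $\|f\|_{H^{1/2}}^2$.

**What is not covered.** We give no rates of convergence, and the method is specific to $\beta=2$. Theorem 3 says nothing about purely singular measures, some of which are treated in [BD2, O], although the criterion of Theorem 1 applies to them. We do not know whether the differentiability assumption in Theorem 4 can be removed.
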